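\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathfrak H}}
\def\E{{\mathcal E}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\Z{{\mathcal Z}}
\def\Lcal{{\mathcal L}}
\def\Ocal{{\mathcal O}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The Griffiths Group of a Very General Abelian Variety]
{Torsion in the Griffiths Group of a Very General Abelian Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
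We show that homological and algebraic equivalence differ on a very general
abelian variety of any dimension $g\geq 5$ with a polarization of type
$(1,1,1,1,2,\ldots,2)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $X$ be a complex abelian variety of dimension $g$ with a polarization
$\theta\in H^2(X,\ZZ)$ of type $(d_1,\ldots,d_g)$, where $d_i$ divides $d_{i+1}$.
Suppose that $(X,\theta)$ is very general in its moduli space. The rational Hodge
classes on $X$ are then the polynomials in $\theta$, so the image of the cycle
class map is known up to finite index. Much less is known about its kernel, and
in particular about the Griffiths group $\Griff^p(X)$ of homologically trivial
cycles of codimension $p$ modulo algebraic equivalence. The first question to ask
is: Can this group be non-zero when $g$ is large?

For $g=3$ it is non-zero by Ceresa \cite{Ce}. It has infinite rank by Nori
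\cite{No}, and it is infinite modulo every prime by Totaro \cite{To2}. For $g=4$
and $g=5$ non-zero classes are provided by Prym curves, see Fakhruddin \cite{Fa}
and Qui\~nones Estrella \cite{Qu}. These constructions use that $X$ is isogenous
to a Jacobian or a Prym variety. For $g\geq 6$ we know of no example in the
literature, for any type of polarization. We give examples in all dimensions
$g\geq 5$.

\begin{theorem}\label{th:main}
Let $X$ be a very general polarized abelian variety of dimension $g\geq 5$ and
type $(d_1,\ldots,d_g)$, with $d_4$ odd and $d_5$ even. There is a cycle
$z\in\CH^3(X)$, of order a power of $2$, which is homologically trivial and does
not lie in $2\CH^3(X)$. In particular $z$ is not algebraically trivial, and
$\Griff^3(X)$ contains an element of order $2$.
\end{theorem}

For instance, one can take for $X$ the quotient of a very general principally
polarized abelian variety by an isotropic group of sixteen $2$-torsion points.
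The cycle is explicit. For $d_4=1$ it is $\Theta^3-W$, where $\Theta$ is a
symmetric divisor of class $\theta$ and $W$ is the direct image of a Chern class
on a conic bundle over a double cover of $X$.

Torsion in Griffiths groups of other complex varieties was found by Totaro
\cite{To1}, Soul\'e and Voisin \cite{SV} and Schreieder \cite{Sch}. Our class is
invisible in complex cobordism, because $X$ is topologically a torus. In
\S\ref{sec:appl} we show that it can be represented by a torsion cycle with zero
Abel--Jacobi invariant. Torsion is sensitive to isogenies, and we do not decide
whether the Griffiths groups vanish for a principal polarization, or after
tensoring with $\QQ$, when $g\geq 6$.

The proof requires the following result, which will be applied in dimension $g-1$.

\begin{theorem}\label{th:codim2}
Let $X$ be a very general polarized abelian variety of dimension $g\geq 4$ and
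type $(1,1,1,d_4,\ldots,d_g)$. The class of every cycle of codimension $2$ on $X$
is an integral multiple of $\theta^2$. In particular it is divisible by $2$ in
$H^4(X,\ZZ)$.
\end{theorem}

For a principal polarization this is due to Engel, de Gaay Fortman and Schreieder
\cite{EGFS}; see \cite{ES} for other primes in higher codimension. We need the case
where $d_4$ is even, and we give a proof that is independent of their matroid
method.

The plan is as follows. We specialize $X$ to a product $E\times X'$ and let the
elliptic curve $E$ degenerate, a device used by Gabber \cite[Appendix]{CT} and by
Benoist and Ottem \cite{BO}. Together with a rigidity property of normal
functions this proves Theorem \ref{th:codim2}. A second application of the same
degeneration restricts the classes in $H^5(X,\FF_2)$ that are supported in
codimension $2$. By an argument of Bloch and Esnault \cite{BE} the divisibility of
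$z$ then becomes a question on monodromy. We find that if $z$ were divisible by
$2$, a certain group of transvections would fix a theta characteristic, and it
does not. The cycle $W$ is available because at most four of the $d_i$ are odd,
and Theorem \ref{th:codim2} applies to $X'$ because at least four are odd.

All Chow groups have integral coefficients. Algebraically trivial cycles form a
divisible group, since this group is generated by images of Jacobians. Projective
bundles parametrize quotients of rank one. Our references for abelian varieties
and for normal functions are \cite{BL} and \cite{Vo}.

\section{Families and degenerations of torus rank one}\label{sec:families}
Let $\Lambda$ be a lattice with basis $e_1,f_1,\ldots,e_g,f_g$ and dual basis
$a_1,b_1,\ldots,a_g,b_g$. We put
$$
\theta=\sum_i d_i\,a_i\wedge b_i,\qquad
\theta_p=\theta^p/p!\in\wedge^{2p}\Lambda^*.
$$
Let $\HH$ be the Siegel space of complex structures $\tau$ on $\Lambda_\RR$ for
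which $\theta$ is an ample class on $X_\tau=\Lambda_\RR/\Lambda$. For a
torsion-free congruence subgroup $\Gamma\subset{\rm Sp}(\Lambda,\theta)$ the
quotient $M=\Gamma\backslash\HH$ is smooth and quasi-projective, and it carries a
universal abelian scheme $\X\to M$.

We fix a countable algebraically closed field $k\subset\CC$ over which the moduli
spaces and the universal objects used below are defined. A complex point of a
$k$-variety is called generic if it lies on no proper closed subset defined over
$k$. We call $X_\tau$ very general if its moduli point is generic. The rational
Hodge classes of degree $2p$ are then the multiples of $\theta_p$, by Mattuck's
theorem \cite[Theorem 17.4.1]{BL}.

Let $X_\tau$ be very general and let $Z$ be a cycle, or $Y$ a closed subscheme, on
$X_\tau$. We spread it out by taking the closure over $k$ of the corresponding
point in a fibre product of relative Hilbert schemes and resolving the
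singularities. This gives a smooth connected $k$-variety $S$, a projective
surjective morphism $S\to M$, a generic point $s_0\in S(\CC)$ over the moduli point
of $X_\tau$, and a cycle $\Z$, or an $S$-flat closed subscheme $\Y$, on $\X_S$ with
the given fibre at $s_0$.

We write $\tilde S$ for the connected component of $S\times_M\HH$ that contains
$(s_0,\tau)$. It is a covering space of $S$, and for $s\in\tilde S$ the fibre $X_s$
is identified with the real torus $\Lambda_\RR/\Lambda$. The map $\tilde S\to\HH$
is proper and its image has an interior point, so it is surjective. The inverse
image in $\tilde S$ of a non-empty Zariski open subset of $S$ is connected and
dense.

By a \emph{splitting} we mean an orthogonal decomposition
$\Lambda=\langle x,x'\rangle\oplus\Lambda'$, together with a complex structure on
$\Lambda'_\RR$ for which $\theta'=\theta|_{\Lambda'}$ is ample on
$X'=\Lambda'_\RR/\Lambda'$. For a class $\gamma\in\wedge^n\Lambda^*\otimes A$ with
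coefficients in an abelian group $A$ we define
$$
\gamma_x\in H^{n-1}(X',A)\qquad\text{by}\qquad
\gamma_x(\beta)=\gamma(x\wedge\beta),\quad \beta\in\wedge^{n-1}\Lambda'.
$$

\begin{lemma}\label{le:curve}
Let $S$ and $\tilde S$ be as above, and let a splitting be given. There are a smooth
projective elliptic surface $\E\to\bar C$, a dense Zariski open subset
$C\subset\bar C$, a morphism $C\to S$ and a small disc $\Delta$ around a point
$0\in\bar C\setminus C$ with the following properties.
\begin{enumerate}
\item We have $\X_C\cong\E_C\times X'$.
\item The fibre $E_0$ is a cycle of $n\geq 3$ smooth rational curves.
\item The map from the universal cover $\tilde\Delta$ of
$\Delta^*=\Delta\setminus\{0\}$ to $S$ has a lift to $\tilde S$ that identifies
$H_1(E_t)\oplus H_1(X')$ with $\langle x,x'\rangle\oplus\Lambda'$ and the vanishing
cycle with $\pm x$.
\end{enumerate}
\end{lemma}
\begin{proof}
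The products $E\times X'$ form an upper half plane $\mathfrak h\subset\HH$. Let
$C_0$ be its quotient by a principal congruence subgroup of
${\rm SL}(\langle x,x'\rangle)$ which has level at least $3$ and lies in $\Gamma$.
We get a morphism $C_0\to M$, under which $\X$ pulls back to the product of the
universal elliptic curve with $X'$.

Choose a general point of $\mathfrak h$ and a point of $\tilde S$ over it. The
resulting point of $S\times_MC_0$ lies on a component that dominates $C_0$, hence
on an irreducible closed curve that dominates $C_0$. Let $C$ be the normalization
of this curve; it is finite over $C_0$. A connected component of
$C\times_{C_0}\mathfrak h$ passing through the chosen point maps into $\tilde S$,
and it is finite and surjective over $\mathfrak h$. Consider in it the inverse
image of a small horodisc at the cusp where $x$ vanishes. Any component of this
inverse image covers a punctured disc in $C$. We let $\E$ be the minimal regular
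model of the elliptic curve over the completion $\bar C$ of $C$.
\end{proof}

We shall use the following notation. If $\pi$ is a topological fibre bundle with
base $S$ and $c$ is a class of degree $n$ on the total space that vanishes on the
fibres, the Leray spectral sequence gives a class
$$
\delta(c)\in H^1(S,R^{n-1}\pi_*\ZZ).
$$
For $c'$ of even degree $\delta(c\cup c')$ is the product of $\delta(c)$ with the
restriction of $c'$ to the fibres. We regard the Abel--Jacobi invariant of a
homologically trivial cycle $y$ of codimension $p$ as an element
$$
\AJ(y)\in H^{2p-1}(X,\RR)/H^{2p-1}(X,\ZZ)=\Hom(\wedge^{2p-1}\Lambda,\RR/\ZZ).
$$
For a family of such cycles, $\delta(y)$ is up to sign the obstruction to lifting
the normal function $s\mapsto\AJ(y_s)$ to a continuous section of the real vector
bundle with fibres $H^{2p-1}(X_s,\RR)$, see \cite[\S 8.2.2]{Vo}.

\section{Specialization of supports and of normal functions}\label{sec:spec}
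We extract two pieces of information from the special fibre $E_0\times X'$.

\begin{lemma}\label{le:support}
Let $X_\tau$ be very general and let $\gamma\in H^5(X_\tau,\FF_2)$ vanish on the
complement of a Zariski closed subset $Y$ of codimension at least $2$. Then for
every splitting, $\gamma_x\in H^4(X',\FF_2)$ is the class of an algebraic cycle.
\end{lemma}
\begin{proof}
Spread $Y$ out to $\Y\subset\X_S$. We claim that $\gamma$ vanishes on
$X_s\setminus Y_s$ for all $s\in\tilde S$. The complement of $\Y$ is a topological
fibre bundle over a dense Zariski open subset of $S$ defined over $k$. This subset
contains $s_0$, so the claim holds on its inverse image, which is dense in
$\tilde S$. A compact $5$-cycle that misses $Y_s$ also misses $Y_{s'}$ for $s'$ near
$s$. The claim follows.

Now apply Lemma \ref{le:curve}. Let $Y_0\subset E_0\times X'$ be the fibre over $0$
of the closure of $\Y_C$ in $\E\times X'$. It has dimension at most $g-2$. Choose a
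component $\GG_m$ of the smooth locus of $E_0$, take the closure of
$Y_0\cap(\GG_m\times X')$ in ${\mathbb A}^1\times X'$, and let $Y'\subset X'$ be its
fibre over the origin of ${\mathbb A}^1$. Then $\dim Y'\leq g-3$, so $Y'$ has
codimension at least $2$ in $X'$.

Let $\beta$ be a compact $4$-cycle modulo $2$ in $X'\setminus Y'$. For a
sufficiently small circle $c\subset\GG_m$ around the origin, $c\times\beta$ misses
$Y_0$. Since $\E\to\bar C$ is a submersion along $c$, the circle deforms to a circle
$c_t\subset E_t$ of class $\pm x$, and $c_t\times\beta$ misses $Y_t$ for small $t$.
Hence $\gamma_x(\beta)=0$. Thus $\gamma_x$ vanishes on $X'\setminus Y'$, and it is
a sum of classes of components of $Y'$ of codimension $2$.
\end{proof}

\begin{lemma}\label{le:limit}
In the situation of Lemma \ref{le:curve}, let $y\in\CH^p(\E_C\times X')$ be
homologically trivial on the fibres over $C$. Let $\beta\in H_{2p-2}(X',\ZZ)$ be
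annihilated by all algebraic classes in $H^{2p-2}(X',\ZZ)$. Suppose that
$\AJ(y_t)(u\wedge\beta)$ is constant on $\tilde\Delta$ for $u=x$ and for $u=x'$.
Then $\AJ(y_t)(x\wedge\beta)=0$.
\end{lemma}
\begin{proof}
Extend $y$ to a cycle $\bar y$ on $\E\times X'$ and form the slant product
$c=[\bar y]/\beta\in H^2(\E,\ZZ)$. The degree of $c$ on a component $F$ of $E_0$ is
the value on $\beta$ of the algebraic class ${\rm pr}_{X'*}(\bar y|_{F\times X'})$,
so it is zero. Since $\E_\Delta$ retracts onto $E_0$, the class $c$ vanishes on
$\E_\Delta$.

The homomorphisms $\chi_t(u)=\AJ(y_t)(u\wedge\beta)$ form a locally constant
section over $\Delta^*$ of the bundle with fibres $\Hom(H_1(E_t),\RR/\ZZ)$. The
obstruction to lifting it to $\Hom(H_1(E_t),\RR)$ is
$\pm\delta(y)/\beta=\pm\delta(c)=0$. A continuous lift $\tilde\chi$ is again locally
constant, and it is therefore invariant under the monodromy $x'\mapsto x'\pm nx$.
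This gives $\tilde\chi(x)=0$.
\end{proof}

\section{Cycles of codimension two}\label{sec:codim2}
In this section $g\geq 4$ and $d_1=d_2=d_3=1$, and we prove Theorem
\ref{th:codim2}. By an \emph{isotropic torus} we mean the homomorphism
$T:(\RR/\ZZ)^3\to\Lambda_\RR/\Lambda$ defined by three mutually orthogonal vectors
$x_1,x_2,x_3\in\Lambda$. We view it as a $3$-cycle of class
$x_1\wedge x_2\wedge x_3$.

The following rigidity statement goes back to Nori, cf.\ \cite{Fa}. We include a
proof, by the method of Green \cite{Gr} and Voisin \cite[Ch.\ 7]{Vo}.

\begin{lemma}\label{le:rigid}
Let $S$ and $\tilde S$ be as in \S\ref{sec:families} and let $y\in\CH^2(\X_S)$ be
homologically trivial on the fibres. For every isotropic torus $T$ the function
$\AJ(y_s)(T)$ is constant on $\tilde S$.
\end{lemma}
\begin{proof}
By continuity we may replace $S$ by the open subset where $S\to M$ is smooth. Let
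$V$ be the variation of Hodge structure $H^3/(\theta\wedge H^1)$, with the image of
$H^3(X_s,\ZZ)$ as lattice. The class of $T$ is an integral linear form on $V$. So
it suffices to show that the normal function $\nu$ defined by $y$ with values in
$V_\CC/(F^2+V_\ZZ)=V_\RR/V_\ZZ$ is locally constant.

Consider the complex
\begin{equation}\label{eq:dR}
F^2{\mathcal V}\longrightarrow F^1{\mathcal V}\otimes\Omega^1_S
\longrightarrow {\mathcal V}\otimes\Omega^2_S
\end{equation}
given by the Gauss--Manin connection $\nabla$ on ${\mathcal V}=V\otimes\Ocal_S$. At a
point of $S$ its graded pieces are
\begin{equation}\label{eq:koszul}
V^{p,3-p}\longrightarrow V^{p-1,4-p}\otimes\Omega^1_S
\longrightarrow V^{p-2,5-p}\otimes\Omega^2_S,\qquad p\geq 2.
\end{equation}
These are summands of the complex that computes
$H^*({\mathfrak u}\oplus{\mathfrak t},V_\CC)$. Here ${\mathfrak u}$ is the tangent
space of $\HH$, which is the nilradical of a Siegel parabolic in
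${\mathfrak{sp}}_{2g}$, and the relative tangent space ${\mathfrak t}$ acts
trivially.

The representation $V_\CC$ is irreducible, and its highest weight is the third
fundamental weight $\varpi$. Let $\alpha$ be the long simple root. By Kostant's
theorem \cite[Theorem 5.14]{Ko}, the spaces $H^0({\mathfrak u},V_\CC)$ and
$H^1({\mathfrak u},V_\CC)$ are irreducible under the Levi factor, with highest
weights $\varpi$ and $\varpi-(\langle\varpi,\alpha^\vee\rangle+1)\alpha$. The first
space is $V^{0,3}$. Since $g\geq4$ we have $\langle\varpi,\alpha^\vee\rangle=0$, so
the second is a subquotient of $V^{0,3}\otimes{\mathfrak u}^*$. The remaining
summand of $H^1({\mathfrak u}\oplus{\mathfrak t},V_\CC)$ is
$V^{0,3}\otimes{\mathfrak t}^*$. Therefore \eqref{eq:koszul} is exact on the left
and in the middle for all $p\geq2$, and so is \eqref{eq:dR}.

A local holomorphic lift $v$ of $\nu$ to ${\mathcal V}$ satisfies
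$\nabla v\in F^1{\mathcal V}\otimes\Omega^1_S$. By the exactness just proved we can
choose $v$ flat, and it is then unique up to $V_\ZZ$. The imaginary part of $v$ is
thus a global flat section of $V_\RR$. It vanishes, because the monodromy group
has finite index in $\Gamma$. Hence $v$ is real and flat.
\end{proof}

We want to evaluate on $T$ also cycles that are not homologically trivial. For
this we use the differential characters of Cheeger and Simons \cite{CS}. A
character of degree $n$ on a manifold is a homomorphism $h$ from smooth
$(n-1)$-cycles to $\RR/\ZZ$ whose value on a boundary $\partial c$ is the integral
over $c$ of a fixed $n$-form, the curvature. It has an integral cohomology class
$[h]$ of degree $n$. The characters form a graded commutative ring, contravariant
for smooth maps, on which the curvature and the class are multiplicative. The
characters with curvature zero are called flat. They form the group
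$H^{n-1}(-,\RR/\ZZ)$, and the product of a flat character $u$ with $h$ is
$\pm u\cup[h]$.

A character of degree $1$ is a smooth map $\hat a$ to $\RR/\ZZ$, and
\begin{equation}\label{eq:square}
\hat a\cdot\hat a=\tfrac12[\hat a]\in H^1(-,\RR/\ZZ).
\end{equation}
It is enough to check this for the identity map of the circle. The product of the
two coordinates on $(\RR/\ZZ)^2$ vanishes on the two axes and has the area form as
curvature. The axes and the diagonal bound a triangle of area $1/2$, which proves
\eqref{eq:square}.

A cycle $Z$ of codimension $p$ together with a Green current defines a character of
degree $2p$, compatibly with sums, products and pull-backs, see Gillet and Soul\'e
\cite{GS} and Harris \cite{Ha}. On an abelian variety we choose the current so that
the curvature is translation invariant, and we write $\hat Z$ for the resulting
character. Invariant forms are stable under products and under pull-back by
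homomorphisms, so $Z\mapsto\hat Z$ respects both operations. If $Z$ is
homologically trivial, then $\hat Z$ is flat and equals $\AJ(Z)$ for a suitable
sign convention. In a smooth family $\hat Z_s$ depends continuously on $s$. Indeed,
it is the restriction of a character on the total space, corrected by a form that
is obtained from the curvature by means of the Green operator of the fibre.

For a symmetric integral $3\times3$ matrix $R$, let $T_R$ be the isotropic torus
defined by
$$
x_i=e_i+\sum_{j=1}^3R_{ij}f_j,\qquad i=1,2,3.
$$

\begin{proposition}\label{pr:vanish}
If $X_\tau$ is very general and $Z\in\CH^2(X_\tau)$, then $\hat Z(T_R)=0$ for all $R$.
\end{proposition}
\begin{proof}
The class $\theta_2$ is not divisible, so $[Z]=m\theta_2$ with $m\in\ZZ$. Spread $Z$
out to a cycle $\Z$ on $\X_S$. The Poincar\'e bundle and the polarization give a
divisor $H$ on $\X_S$ of class $2\theta$ on the fibres, and $8\Z-mH^2$ is
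homologically trivial on the fibres. The pull-back of $\hat H_s$ to an isotropic
torus $T$ is flat and has class zero, so its square vanishes. By Lemma
\ref{le:rigid} the function $8\hat Z_s(T)$ is constant on $\tilde S$. By continuity
$\hat Z_s(T)$ is constant as well.

Put $x=x_1$ and $x'=f_1$. Then $\theta(x,x')=1$, so
$\Lambda=\langle x,x'\rangle\oplus\Lambda'$, where the orthogonal complement
$\Lambda'$ contains $x_2$ and $x_3$. Take $X'$ very general and apply Lemma
\ref{le:curve}. Let $D$ be a divisor of class $\theta'$ on $X'$. Let $Z'$ be the
restriction of some $Z_t$ to $\{0\}\times X'$; its class is $m\theta'_2$. The cycles
$$
y_t=Z_t-m\,(\{0\}\times D)-E_t\times Z'
$$
on $E_t\times X'$ are homologically trivial.

Let $T'\subset X'$ be the $2$-torus defined by $x_2,x_3$, with class $\beta$. For
$u=x$ or $x'$ let $T_u$ be the isotropic torus defined by $u,x_2,x_3$. The character
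of $E_t\times Z'$ vanishes on $T_u$, because there it is pulled back from the
surface $T'$. The character of $\{0\}\times D$ also vanishes on $T_u$, because there
it is the product of a flat character from the circle with a character of class
$\theta'|_{T'}=0$. Hence $\AJ(y_t)(u\wedge\beta)=\hat Z_t(T_u)$, and this is
constant. All divisor classes on $X'$ are proportional to $\theta'$, so they
annihilate $\beta$. Lemma \ref{le:limit} now gives $\hat Z_t(T_x)=0$. As $T_x=T_R$,
the constant $\hat Z_s(T_R)$ is zero.
\end{proof}

The linear forms $a_i,b_i$ define maps $\hat a_i,\hat b_i$ from
$\Lambda_\RR/\Lambda$ to $\RR/\ZZ$. The character
$$
\kappa=\sum_{i<j}d_id_j\,\hat a_i\,\hat b_i\,\hat a_j\,\hat b_j
$$
has curvature $\theta_2$.

\begin{lemma}\label{le:kappa}
We have $\kappa(T_R)=\sigma(R)/2$, where
$\sigma(R)=R_{12}R_{13}+R_{12}R_{23}+R_{13}R_{23}$.
\end{lemma}
\begin{proof}
In the coordinates $\hat t_1,\hat t_2,\hat t_3$ of $(\RR/\ZZ)^3$ the pull-back of
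$\kappa$ is
$$
\sum_{i<j\leq3}\ \sum_{l,n\leq 3}R_{il}R_{jn}\,
\hat t_i\,\hat t_l\,\hat t_j\,\hat t_n .
$$
Every monomial contains a repeated variable. By \eqref{eq:square} its value on the
fundamental cycle is $1/2$ if all three variables occur in it, and $0$ otherwise.
So the pair $(i,j)=(1,2)$ contributes one half of
$$
R_{13}(R_{12}+R_{22}+R_{23})+(R_{11}+R_{12})R_{23}
=\sigma(R)+R_{11}R_{23}+R_{22}R_{13}.
$$
The other two pairs give the analogous expressions. In the sum, $\sigma(R)$ occurs
three times and each term with a diagonal entry occurs twice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:codim2}]
Let $[Z]=m\theta_2$. The character $\phi=m\kappa-\hat Z$ is flat, so it is a
homomorphism $\wedge^3\Lambda\to\RR/\ZZ$. By Proposition \ref{pr:vanish} and Lemma
\ref{le:kappa},
$$
\phi(x_1\wedge x_2\wedge x_3)=m\,\sigma(R)/2\qquad\text{for all } R.
$$
Taking $R$ diagonal, we find that $\phi$ vanishes on all $u_1\wedge u_2\wedge u_3$
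with $u_i\in\{e_i,f_i\}$.

Next take $R_{23}=R_{32}=1$, $R_{11}=r$ and the other entries zero. The difference
between the cases $r=1$ and $r=0$ shows that $\phi$ vanishes on
$f_1\wedge(e_2+f_3)\wedge(e_3+f_2)$. It therefore vanishes on
$$
w=f_1\wedge(e_2\wedge f_2-e_3\wedge f_3).
$$
Finally take $R_{12}=R_{21}=r$, $R_{13}=R_{31}=r'$ and the other entries zero. This
gives
$$
\phi\bigl((e_1+rf_2+r'f_3)\wedge(e_2+rf_1)\wedge(e_3+r'f_1)\bigr)=m\,rr'/2 .
$$
The only term of the argument that involves both $r$ and $r'$ is $-rr'w$. The
alternating sum over $r,r'\in\{0,1\}$ yields $m/2=-\phi(w)=0$ in $\RR/\ZZ$. So $m$
is even.
\end{proof}

\section{A symmetric cycle of class $\theta^3$}\label{sec:cycle}
From now on $g\geq5$, $d_1=\cdots=d_4=1$ and $d_5$ is even. We construct a symmetric
cycle of class $\theta^3$ over a base on which $\theta$ is not represented by a
symmetric divisor. It is a twisted form of the locus where a $2\times4$ matrix has
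rank at most one. Segre varieties were used in a similar way by Karpenko \cite{Ka}
on Severi--Brauer varieties of decomposable algebras.

Define lattices
$\Lambda\supset\Lambda_1\supset\Lambda_2\supset\Lambda_3\supset\Lambda_4$ by
successively doubling basis vectors: first $f_4$, then both $f_1$ and $f_2$, then
$f_3$, and finally $e_3$. The form $\theta/2$ is integral on $\Lambda_3$. Let
$\Gamma$ be the group of elements of ${\rm Sp}(\Lambda,\theta)$ that preserve
$\Lambda_i$ and act trivially on $\Lambda_i/6\Lambda_i$ for $i=3,4$. It is a
torsion-free congruence subgroup. It acts trivially on $\Lambda/\Lambda_4$, because
$2\Lambda\subset\Lambda_4$. Over $M=\Gamma\backslash\HH$ we thus have isogenies
$$
\X_4\longrightarrow\X_3\overset{q}{\longrightarrow}\X_2\longrightarrow\X_1
\overset{r}{\longrightarrow}\X
$$
of degrees $2,2,4,2$, and the elements of $\Lambda/\Lambda_4$ are $2$-torsion
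sections of $\X_4$.

The symmetric line bundles of class $\theta/2$ on a fibre of $\X_3$ correspond, by
the Appell--Humbert theorem, to the quadratic forms on $\Lambda_3/2\Lambda_3$ with
polar form $\theta/2$. The group $\Gamma$ fixes each of them. So there is a line
bundle $N$ on $\X_3$ of class $\theta/2$, trivial along the zero section, with
$[-1]^*N\cong N$. Let $N_4$ be its pull-back to $\X_4$, and consider the bundle
$F=q_*N$ of rank $2$ on $\X_2$.

We have $q^*F=N\oplus t_{f_3}^*N$, where $t_v$ denotes translation by $v$. On each
fibre $t_{f_3}^*N\otimes N^{-1}$ is the flat line bundle with character
$\lambda\mapsto(-1)^{\theta(f_3,\lambda)}$, which is trivial on $\Lambda_4$. By the
seesaw theorem the pull-back of $F$ to $\X_4$ is $N_4\otimes Q$ for a bundle $Q$ of
rank $2$ on $M$. Hence
$$
\PP(F)=(\X_4\times_M\PP(Q))/G,\qquad
G=\Lambda_2/\Lambda_4=\langle e_3,f_3\rangle .
$$
Since ${\rm PGL}(Q)$ is affine over $M$, an automorphism of $\X_4\times_M\PP(Q)$ that
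covers an $M$-automorphism of $\X_4$ is a product of automorphisms of the two
factors. In particular $G$ commutes with the group
$G'=\langle f_1,f_2\rangle\cong(\ZZ/2)^2$, acting by translations on the first factor
and trivially on the second. So $G'$ acts on $\PP(F)$, and this action lifts the
Galois action of $\X_2\to\X_1$. Let
$$
\psi:\PP(F)\to P=\PP(F)/G',\qquad p:P\to\X_1
$$
be the quotient map, which is \'etale of degree $4$, and the resulting smooth conic
bundle. We define
$$
W=r_*\,p_*\,c_4(\psi_*\Ocal(1))\in\CH^3(\X).
$$

\begin{proposition}\label{pr:W}
We have $[-1]^*W=W$ in $\CH^3(\X)$. If $\Theta$ is a symmetric divisor class of
cohomology class $\theta$ on a fibre $X$, then $\Theta^3-W|_X$ is killed by a power
of $2$ in $\CH^3(X)$. In particular $W$ has class $\theta^3$ on every fibre.
\end{proposition}
\begin{proof}
The symmetry of $N$ gives an automorphism $j$ of $\PP(F)$ over $[-1]$ with
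$j^*\Ocal(1)\cong\Ocal(1)$. Its lift to $\X_4\times_M\PP(Q)$ over $[-1]$ is a product
automorphism, so it commutes with the $2$-torsion translations in $G'$. Hence $j$
descends to an automorphism of $P$ over $[-1]$ that preserves $\psi_*\Ocal(1)$. This
proves the first statement.

For the second we work on a fibre and tensor the Chow groups with $\ZZ[1/2]$.
Pull-back by our isogenies is then injective. The base change of $p$ to $X_4$ is the
projection $X_4\times\PP^1\to X_4$, and $\psi_*\Ocal(1)$ becomes
$$
\bigoplus_{v\in G'}t_v^*N_4\boxtimes\Ocal(1).
$$
Each $t_v^*N_4$ is symmetric of class $\theta/2$, so its square differs from the
pull-back of $\Ocal(\Theta)$ by a $2$-torsion line bundle. With $\xi=c_1(\Ocal(1))$,
the fourth Chern class of the sum is therefore $(\Theta/2+\xi)^4$, and its direct
image is $4(\Theta/2)^3$. This shows that
$p_*c_4(\psi_*\Ocal(1))=\frac12r^*\Theta^3$. As $r$ has degree $2$, we get
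$W|_X=\Theta^3$ in $\CH^3(X)\otimes\ZZ[1/2]$. The last statement follows because
$H^6(X,\ZZ)$ is torsion-free.
\end{proof}

\section{A monodromy calculation -- Proof of the main theorem}\label{sec:proof}
We keep the notation of \S\ref{sec:cycle}. Let $B\to M$ be the component of the
relative Picard scheme of $\X$ that parametrizes line bundles of class $\theta$. It
is a torsor under the dual abelian scheme, so $\pi_1(B)\to\Gamma$ is surjective. Let
$\Lcal$ be the universal line bundle on $\X_B$, rigidified along the zero section,
and put
$$
\ell=c_1(\Lcal),\qquad z=\ell^3-W\in\CH^3(\X_B).
$$
The classes of $z$ and of $\ell-[-1]^*\ell$ vanish on the fibres. We obtain
$$
\delta(z)\in H^1(\pi_1(B),\wedge^5\Lambda^*),\qquad
\epsilon=\delta(\ell-[-1]^*\ell)\in H^1(\pi_1(B),\Lambda^*).
$$

For $v\in\Lambda$ let $u_v(\lambda)=\lambda+3\,\theta(v,\lambda)v$. Let $U$ be the
group generated by the transvections $u_v$ with $v=e_1$, $e_2$, $e_1+e_2$. For these
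$v$ the form $\theta(v,-)$ is even on $\Lambda_3$ and $v\in\Lambda_4$, so
$U\subset\Gamma$. Let $\Pi$ be the inverse image of $U$ in $\pi_1(B)$. It preserves
$\Lambda_0=\langle e_1,f_1,e_2,f_2\rangle$ and fixes the other basis vectors. We
write $\epsilon_0$ for the image of $\epsilon$ in $H^1(\Pi,\Lambda_0^*)$. Modulo $2$
it is the class of a torsor of theta characteristics, cf.\ \cite{PR}, as the next
proof shows.

\begin{lemma}\label{le:theta}
The group $H^1(\Pi,\Lambda_0^*)$ has no element of order $2$, and the image of
$\epsilon_0$ in $H^1(\Pi,\Lambda_0^*/2)$ is non-zero.
\end{lemma}
\begin{proof}
The $2$-torsion subgroup of $H^1(\Pi,\Lambda_0^*)$ is the cokernel of
$(\Lambda_0^*)^\Pi\to(\Lambda_0^*/2)^\Pi$. Both groups of invariants consist of the
linear forms that vanish on $e_1$ and $e_2$, so the cokernel is zero.

By the Appell--Humbert theorem the fibre of $B\to M$ is the set of maps
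$\chi:\Lambda\to\RR/\ZZ$ with
$$
\chi(\lambda+\mu)=\chi(\lambda)+\chi(\mu)+\theta(\lambda,\mu)/2,
$$
and $\Lcal\otimes[-1]^*\Lcal^{-1}$ is the flat line bundle with character $2\chi$.
Up to sign, $\epsilon$ is the obstruction to lifting the section $2\chi$ to
$\Hom(\Lambda,\RR)$. Its reduction modulo $2$ is therefore the class of the torsor of
characters $\eta$ with $2\eta=2\chi$. The map $\eta\mapsto\chi-\eta$ identifies this
torsor with the set of quadratic forms $\varphi:\Lambda/2\Lambda\to\FF_2$ with polar
form $\theta$, with its natural monodromy action.

So if $\epsilon_0$ vanished modulo $2$, some quadratic form $\varphi$ on
$\Lambda_0/2\Lambda_0$ with polar form $\theta$ would be fixed by $U$. We have
$$
\varphi(u_v\lambda)=\varphi(\lambda)+\theta(v,\lambda)(\varphi(v)+1).
$$
This would force $\varphi(e_1)=\varphi(e_2)=\varphi(e_1+e_2)=1$, which is impossible
because $\theta(e_1,e_2)=0$.
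\end{proof}

We define a $\Pi$-equivariant map
$$
\rho:\wedge^5\Lambda^*\to\Lambda_0^*,\qquad
\rho(\gamma)(x)=\gamma(x\wedge e_3\wedge f_3\wedge e_4\wedge f_4),
$$
and we use the same letter for its reduction modulo $2$. For $a\in\Lambda^*$ we have
$\rho(a\wedge\theta_2)=a|_{\Lambda_0}$.

\begin{lemma}\label{le:delta}
We have $\rho(\delta(z))=3\epsilon_0$ in $H^1(\Pi,\Lambda_0^*)$.
\end{lemma}
\begin{proof}
Write $\bar\ell=[-1]^*\ell$. Since $W$ is symmetric,
$$
z-[-1]^*z=(\ell-\bar\ell)(\ell^2+\ell\bar\ell+\bar\ell^2).
$$
The inversion acts as $-1$ on $\wedge^5\Lambda^*$, so applying $\delta$ gives
$2\delta(z)=3\,\epsilon\wedge\theta^2=6\,\epsilon\wedge\theta_2$. Hence
$2\rho(\delta(z))=6\epsilon_0$, and by Lemma \ref{le:theta} we may divide by $2$.
\end{proof}

\begin{lemma}\label{le:rho}
Let $X$ be a very general fibre. If $\gamma\in H^5(X,\FF_2)$ vanishes on the
complement of a Zariski closed subset of codimension at least $2$, then
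$\rho(\gamma)=0$.
\end{lemma}
\begin{proof}
Let $\{x,x'\}=\{e_i,f_i\}$ with $i=1$ or $2$, let $\Lambda'$ be spanned by the other
basis vectors, and take $X'$ very general. By Lemma \ref{le:support} the class
$\gamma_x\in H^4(X',\FF_2)$ is algebraic. The variety $X'$ has dimension $g-1\geq4$
and type $(1,1,1,d_5,\ldots,d_g)$, so $\gamma_x=0$ by Theorem \ref{th:codim2}. Thus
$\rho(\gamma)$ vanishes on a basis of $\Lambda_0$.
\end{proof}

We can now prove the key statement. The use of cohomology with supports follows
\cite{BE}.

\begin{proposition}\label{pr:nondiv}
If $b\in B(\CC)$ is generic, then $z_b\notin2\CH^3(X_b)$.
\end{proposition}
\begin{proof}
Represent $z$ by a cycle $\Z$ defined over $k$, and suppose that $z_b$ is divisible by
$2$. The relation expressing this is defined over a finitely generated
$k(B)$-algebra, and we can specialize it to a finite extension $K$ of $k(B)$. So
there is a cycle $Z'$ on $\X_K$ such that $\Z_K-2Z'$ is a sum of divisors of rational
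functions on subvarieties of codimension $2$. Let $\Y\subset\X_B$ be the closure of
the images of these subvarieties and of the supports of $Z'$ and $\Z$.

Choose a dense open subset $B^\circ\subset B$, defined over $k$, over which $\Z$ is
flat, the fibres of $\Y$ have codimension at least $2$, and the complement of $\Y$ is
a topological fibre bundle. It contains $b$. The class of $\Z$ in
$H^6_\Y(\X_{B^\circ},\FF_2)$ restricts to zero in
$$
H^6_{Y_b}(X_b,\FF_2)=H_{2g-6}(Y_b,\FF_2),
$$
because $Z_b$ is rationally equivalent on $Y_b$ to twice a cycle. The Leray spectral
sequence with supports in $\Y$ now shows that $\delta(z)$ modulo $2$, restricted to
$B^\circ$, comes from $H^1(\pi_1(B^\circ),H^5_{Y_b}(X_b,\FF_2))$.

Let $I$ be the image of $H^5_{Y_b}(X_b,\FF_2)$ in $H^5(X_b,\FF_2)$. The map
$\pi_1(B^\circ)\to\pi_1(B)$ is surjective. Hence $I$ is stable under $\pi_1(B)$, and
the pull-back map on $H^1$ is injective. We conclude that $\delta(z)$ has image zero
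in
$$
H^1(\pi_1(B),H^5(X_b,\FF_2)/I).
$$
By Lemma \ref{le:rho} we have $\rho(I)=0$. So $\rho(\delta(z))$ has image zero in
$H^1(\Pi,\Lambda_0^*/2)$. This contradicts Lemmas \ref{le:theta} and \ref{le:delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose first that $d_4=1$. Then $X=X_b$ for a generic point $b$ of $B$. Let $\Theta$
be a symmetric divisor class on $X$ of cohomology class $\theta$. By Proposition
\ref{pr:W} the cycle $\Theta^3-W|_X$ is homologically trivial and is killed by a power
of $2$. It is algebraically equivalent to $z_b$, hence congruent to $z_b$ modulo
$2\CH^3(X)$. By Proposition \ref{pr:nondiv} it is not divisible by $2$.

In general, replacing $f_i$ by $f_i/d_i$ for $i\leq4$ defines an isogeny $h:X\to X^+$
of odd degree, where $X^+$ is very general of type $(1,1,1,1,d_5,\ldots,d_g)$. Since
$h_*h^*$ is multiplication by $\deg h$, the pull-back of the cycle just found on $X^+$
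is not divisible by $2$.

A cycle that is not divisible by $2$ is not algebraically trivial. We thus have a
non-zero element of $\Griff^3(X)$ whose order is a power of $2$.
\end{proof}

\section{Applications}\label{sec:appl}
We first record what the theorem gives for principal polarizations.

\begin{corollary}
Let $A$ be a very general principally polarized abelian variety of dimension
$g\geq5$, and let $\Sigma\subset A[2]$ be a subgroup of order $16$ that is isotropic
for the Weil pairing. Then $\Griff^3(A/\Sigma)$ contains an element of order $2$.
Consequently a very general polarized abelian variety of dimension at least $5$, of
any type, is isogenous to one on which homological and algebraic equivalence differ.
\end{corollary}
\begin{proof}
In a suitable symplectic basis $\Sigma$ is generated by $f_1/2,\ldots,f_4/2$. Twice the
principal polarization then descends to a polarization of type $(1,1,1,1,2,\ldots,2)$
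on $A/\Sigma$, and $A/\Sigma$ is very general of this type. For the last statement,
note that a very general polarized abelian variety is isogenous to a very general
principally polarized one.
\end{proof}

The degeneration of \S\ref{sec:families} also determines the Abel--Jacobi invariants
of torsion cycles.

\begin{proposition}\label{pr:AJ}
Let $X$ be very general of type $(1,1,1,1,d_5,\ldots,d_g)$ and let $\Theta$ be a
divisor of class $\theta$. Let $y\in\CH^p(X)$ be a torsion cycle, with $p=2$ or $3$.
Then there is a torsion point $\alpha\in\Pic^0(X)$ with
$\AJ(y)=\AJ(\Theta^{p-1}\cdot\alpha)$.
\end{proposition}
\begin{proof}
Spread $y$ out over $S$. An integer that kills $y$ kills every $y_s$, by
specialization. So $\phi=\AJ(y_s)$ is a constant element of
$\wedge^{2p-1}\Lambda^*\otimes\QQ/\ZZ$ on $\tilde S$.

Let $\{x,x'\}=\{e_i,f_i\}$ for some $i$, let $\Lambda'$ be spanned by the other basis
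vectors, and take $X'$ very general. The algebraic classes of degree $2p-2$ on $X'$
are multiples of $\theta'_{p-1}$, which is a surjective linear form on
$\wedge^{2p-2}\Lambda'$. By Lemma \ref{le:limit} the class $\phi_x$ vanishes on its
kernel. Hence $\phi_x=\lambda(x)\,\theta'_{p-1}$ for some $\lambda(x)\in\QQ/\ZZ$.

These values define an element $\lambda\in\Lambda^*\otimes\QQ/\ZZ$. The difference
$\phi-\lambda\wedge\theta_{p-1}$ vanishes on every monomial in the basis that contains
exactly one of $e_i,f_i$ for some $i$. All monomials of odd degree are of this kind,
so $\phi=\lambda\wedge\theta_{p-1}$. It remains to choose $\alpha$ with
$(p-1)!\,\AJ(\alpha)=\lambda$.
\end{proof}

\begin{corollary}
The cycle $z$ in Theorem \ref{th:main} can be chosen with $\AJ(z)=0$, that is, with
class zero in Deligne cohomology.
\end{corollary}
\begin{proof}
As in the proof of the theorem we may assume that $d_4=1$. Apply Proposition
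\ref{pr:AJ} to $z$. The order of $z$ is a power of $2$, so we may replace $\alpha$ by
its $2$-primary component. The cycle $\Theta^2\cdot\alpha$ is algebraically trivial,
and $z-\Theta^2\cdot\alpha$ has all the required properties.
\end{proof}

Finally, the codimension in Theorem \ref{th:main} cannot be lowered.

\begin{corollary}
If $X$ is as in Proposition \ref{pr:AJ}, then $\Griff^2(X)$ is torsion-free.
\end{corollary}
\begin{proof}
Since algebraically trivial cycles form a divisible group, a torsion class in
$\Griff^2(X)$ is represented by a torsion cycle $y$. The Abel--Jacobi map is injective
on homologically trivial torsion cycles of codimension $2$; this is a consequence of
the Merkurjev--Suslin theorem, see \cite{CTSS}. By Proposition \ref{pr:AJ} we thus have
$y=\Theta\cdot\alpha$, which is algebraically trivial.
\end{proof}

\end{document}
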